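\documentclass[11pt,a4paper,reqno]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\VCSP}{VCSP}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\RR}{\mathbb{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{A dichotomy for valued CSPs in the value oracle model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite-valued constraint language of finite size is either solved by the
basic LP relaxation or requires linear levels of the Lasserre SDP hierarchy,
and its fractional polymorphisms determine which. These relaxations need the
objective to be written as a sum of terms of small arity. Submodular set
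functions can be minimised from their values alone, and it has been asked which
other fractional polymorphisms allow this.

We answer the question for every finite set $\Omega$ of idempotent fractional
operations on a finite domain. Either the functions $f\colon D^n\to[0,1]$ that
admit $\Omega$ can be minimised to within $\varepsilon$ in randomised time
polynomial in $n$ and $1/\varepsilon$, or $2^{cn}$ queries are needed for some
constants $c,\varepsilon>0$. A decidable condition on binary functions
separates the two cases.

We also settle the two best-known instances of the question, with opposite
outcomes. A submodular function on a product of arbitrary finite lattices can
be minimised exactly in deterministic polynomial time, even when the lattices
are part of the input. Minimising a $k$-submodular function requires
exponentially many queries for every $k\ge3$. Thus the oracle model is strictly
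harder than the model in which the basic LP relaxation operates.
\end{abstract}

\section{Introduction}

\subsection{Valued CSPs and convex relaxations}

A valued constraint language $\Gamma$ is a set of cost functions on a finite
domain $D$, and $\VCSP(\Gamma)$ is the problem of minimising a given sum of
functions from $\Gamma$. The power of convex relaxations for this problem is
governed by the \emph{fractional polymorphisms} of $\Gamma$, which are
inequalities generalising submodularity. Thapper and \v{Z}ivn\'y determined the
languages solved by the Sherali-Adams LP hierarchy~\cite{TZ17} and showed that
all others require linear levels of the Lasserre SDP hierarchy~\cite{TZ18}. For
functions that take only finite values, the picture is as follows.

\begin{theorem}[\cite{KTZ,TZ16,TZ18,DW}]\label{thm:old}
Let $\Gamma$ be a finite set of rational-valued functions. If $\Gamma$ has a
binary symmetric fractional polymorphism, then the basic LP relaxation (BLP)
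solves $\VCSP(\Gamma)$. Otherwise, $\VCSP(\Gamma)$ requires linear levels of
the Lasserre SDP hierarchy.
\end{theorem}

For lower bounds against SDP relaxations outside this hierarchy, see Lee,
Raghavendra, and Steurer~\cite{LRS} and Kothari and Lin~\cite{KL26}.

\subsection{The value oracle model}

The BLP has a variable for each entry in the table of each constraint, so it is
of no use for a single constraint on $n$ variables. Yet the example from which
the theory grew has no such restriction. A submodular function on $\{0,1\}^n$
can be minimised in polynomial time given only an oracle for its
values~\cite{GLS,Schrijver,IFF}.

Jeavons, Krokhin, and \v{Z}ivn\'y~\cite{JKZ} asked which fractional
polymorphisms give efficient minimisation in the oracle model; see
also~\cite{KZ17}. Two cases have received particular attention. The first is
submodularity on a finite lattice, where the question is due to Krokhin and
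Larose~\cite{KL08}. The second is $k$-submodularity, where it is due to Huber
and Kolmogorov~\cite{HK12}. Both lie on the tractable side of
Theorem~\ref{thm:old}.

\subsection{Masks}

We show that there is only one obstruction to oracle minimisation. Suppose that
for every $y\in D^n$ the class of functions under study contains
\[
f_y(x)=\min\Bigl\{\sum_i u(x_i),\ \sum_i v_{y_i}(x_i)\Bigr\},
\]
where $u$ and the $v_b$ are fixed unary functions. Suppose also that, for each
fixed $x$ and a random $y$, the first sum is almost surely the smaller one,
while at $x=y$ the second sum lies far below every value of the first. Then
queries reveal nothing about $y$, and an algorithm cannot find the low values.
We call the constant-size gadget that produces such a family a \emph{mask}. The
formal definition is in Section~\ref{sec:masks}.

\subsection{Contributions}

Our main result, Theorem~\ref{thm:main}, covers every class of finite-valued
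functions defined by finitely many idempotent fractional polymorphisms. If the
class has a mask, then exponentially many queries are needed even for constant
relative accuracy. If it has none, then accuracy $\varepsilon$ is achieved in
randomised time polynomial in $n$ and $1/\varepsilon$. In particular, functions
with values in $\{0,\dots,M\}$ are then minimised exactly in time polynomial in
$n$ and $M$.

We do not know whether the dependence on $M$ can always be made logarithmic.
For lattices it can. Theorem~\ref{thm:lattice} gives a deterministic algorithm
for submodular functions on $L_1\times\dots\times L_n$ that is polynomial in
$\sum_i|L_i|$ and $\log M$, with no assumption such as modularity.
Theorem~\ref{thm:ksub} shows that $k$-submodular minimisation needs
exponentially many queries for $k\ge3$. Consequently the tractable side of
Theorem~\ref{thm:old} splits into two non-empty parts
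(Corollary~\ref{cor:three}).

Most of the work is in the algorithm for Theorem~\ref{thm:main}. By LP duality,
the absence of a mask is an inequality that detaches one coordinate of an
unknown minimiser from all the others. We apply such inequalities along a
random path through $D^n$ and obtain a lower bound on $f$ that is a sum of
unary functions. The difficulty is to time the moves of each coordinate so that
this bound is no smaller than the average value of $f$ along the path.

\subsection{Related work}

Polynomial-time oracle algorithms are known for bisubmodular
functions~\cite{Qi,FI}, skew bisubmodular functions~\cite{HK14,FTY}, and
strongly tree-submodular functions on binary trees~\cite{Kol11}. Among
lattices, the distributive case reduces to set functions~\cite{Schrijver}.
Krokhin and Larose~\cite{KL08} obtained further lattices, including the
pentagon, from constructions that preserve tractability. For diamonds,
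Kuivinen~\cite{Kui} gave a pseudo-polynomial algorithm and Fujishige, Kir\'aly,
Makino, Takazawa, and Tanigawa~\cite{FKMTT} a polynomial one. To our knowledge,
the case of general lattices and that of $3$-submodular functions were both
open.

We use several existing ideas. Hiding a planted solution behind a function that
does not depend on it is a standard source of oracle lower
bounds~\cite{FMV,SF}. Our unary lower bounds generalise those of Edmonds' greedy
algorithm~\cite{Edm}, and we use them as subgradients of the Lov\'asz extension
are used in the ellipsoid method~\cite{GLS} and in online
learning~\cite{HazanKale}. Relating pairs of labels through the minimisers of
binary functions follows~\cite{KZ13,TZ16}. Descending along one direction at a
time is modelled on algorithms for L-convex functions~\cite{Kol11,Hirai}.

\section{Preliminaries}

\subsection{Fractional polymorphisms}

Let $D$ be a finite set of \emph{labels}. An $m$-ary \emph{fractional
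operation} $\omega$ is a probability distribution, with rational probabilities,
on operations $g\colon D^m\to D$. It is \emph{idempotent} if $g(a,\dots,a)=a$
for all $a\in D$ and all $g$ in its support. A function $f\colon D^n\to\RR$
\emph{admits} $\omega$ as a fractional polymorphism if
\[
\E_{g\sim\omega}f\bigl(g(x^1,\dots,x^m)\bigr)\le\frac1m\sum_{j=1}^m f(x^j)
\qquad\text{for all }x^1,\dots,x^m\in D^n,
\]
where $g$ acts on each coordinate separately.

\begin{example}
If $D$ is a lattice, the uniform distribution on $\{\wedge,\vee\}$ defines the
\emph{submodular} functions. For $D=\{0,\dots,k\}$, let $a\sqcap b=a\sqcup b=0$
when $a,b$ are distinct and non-zero, and otherwise let $a\sqcap b=\min(a,b)$
and $a\sqcup b=\max(a,b)$. The uniform distribution on $\{\sqcap,\sqcup\}$
defines the \emph{$k$-submodular} functions.
\end{example}

We fix a finite set $\Omega$ of idempotent fractional operations. Constants in
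$O(\cdot)$ may depend on $\Omega$. Let $\F_n$ be the set of $n$-ary functions
admitting every member of $\Omega$, and let $\F=\bigcup_n\F_n$. Each $\F_n$ is
a rational polyhedral cone containing the constant functions. It follows from
the definition that $\F$ is closed under permuting and identifying variables,
adding dummy variables, and minimising over a variable. By idempotence, it is
also closed under fixing a variable to a label. In particular, the \emph{slice}
\[
f^z_i(b)=f(z_1,\dots,z_{i-1},b,z_{i+1},\dots,z_n)
\]
of $f\in\F_n$ belongs to $\F_1$.

We write $\Delta(X)$ for the set of probability distributions on $X$ and
$\delta_x$ for the point mass at $x$. For a signed measure $\sigma$ and a
function $u$, we write $\sigma(u)=\sum_x\sigma(x)u(x)$ and
$\|\sigma\|=\sum_x|\sigma(x)|$.

\subsection{Cores, edges, and directions}\label{sec:cores}

Fix an inclusion-minimal set $B\subseteq D$ on which every $u\in\F_1$ attains
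its minimum. We call $B$ the \emph{core}. Changing one coordinate at a time
shows that any minimisation of a function in $\F$, over some or all of its
variables, can be restricted to labels in $B$.

By minimality, for each $a\in B$ there is a rational $u_a\in\F_1$ with
$u_a(a)=0$ and $u_a\ge1$ on $B\setminus\{a\}$. Let $C_0\ge1$ bound these
functions. For $a\in B^m$, put $U_a(x)=\sum_iu_{a_i}(x_i)$. Using multiples of
$u_a$ and $u_b$ and constants, we see that every real function on a two-element
set $\{a,b\}\subseteq B$ extends to a member of $\F_1$.

\begin{definition}
A pair $(a,w)$ of distinct points of $B^m$ is an \emph{edge} if there is a
non-negative $g\in\F_m$ whose zeros in $B^m$ are exactly $a$ and $w$. We call
$g$ a \emph{witness}.
\end{definition}

Adding a large multiple of a witness confines a variable that is being
minimised over to the two ends of an edge of $B$.

For edges $e=(e_0,e_1)$ and $e'=(e'_0,e'_1)$ of $B$, write $e\sim e'$ if
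$((e_0,e'_0),(e_1,e'_1))$ is an edge of $B^2$. This relation is symmetric. It is
also transitive, as one sees by adding two witnesses and minimising over their
common variable. Hence it is an equivalence relation on $\{e\mid e\sim e\}$. We
call its classes \emph{directions}. For a direction $T$ and $a\in B$, let
\[
E_T(a)=\{a\}\cup\{b\mid(a,b)\in T\},
\]
and for $a\in B^n$ let $E_T(a)=\prod_iE_T(a_i)$.

If an edge $(a,w)$ of $B^n$ changes at least two coordinates, then
$w\in E_T(a)$ for some direction $T$. Indeed, minimising a witness over all but
two of the changed coordinates, say $i$ and $j$, and over the unchanged ones,
gives $(a_i,w_i)\sim(a_j,w_j)$.

\begin{lemma}\label{lem:decomp}
For $a,y\in B^m$ there are rationals $\lambda_w\ge0$, indexed by the edges
$(a,w)$, such that $\sum_w\lambda_w\le C_0m$ and
\begin{equation}\label{eq:decomp}
g(y)-g(a)\ge\sum_w\lambda_w\bigl(g(w)-g(a)\bigr)\qquad\text{for all }g\in\F_m.
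\end{equation}
\end{lemma}

\begin{proof}
In this proof all functions are restricted to $B^m$. The bound on
$\sum_w\lambda_w$ follows from~\eqref{eq:decomp} with $g=U_a$. Suppose
that~\eqref{eq:decomp} has no solution. By Farkas' lemma there is $g\in\F_m$
with $g(a)=0$, $g(y)<0$, and $g(w)\ge0$ for every edge $(a,w)$.

Take the least $t>0$ with $g+tU_a\ge0$. The zero set $Z_0$ of this function
properly contains $\{a\}$, and $g<0$ on $Z_0\setminus\{a\}$. Choose a
non-negative $g'\in\F_m$ whose zero set $Z$ is minimal subject to
$\{a\}\subsetneq Z\subseteq Z_0$.

Let $w\in Z\setminus\{a\}$ and $h=U_w-U_w(a)$. Take the least $t'>0$ with
$h+t'U_a\ge0$ on $Z$. For large $K$, the function $h+t'U_a+Kg'$ is
non-negative, and its zero set lies in $Z$ and properly contains $\{a\}$. By
minimality, $h=-t'U_a$ on $Z$. So $w$ is the unique maximiser of $U_a$ on $Z$.
Since $w$ was arbitrary, $Z=\{a,w\}$. Then $(a,w)$ is an edge with $g(w)<0$, a
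contradiction.
\end{proof}

\section{Lower and Upper Bounds for Oracle Minimisation}

\subsection{The Oracle Problem}

An instance consists of integers $n,M\ge1$ and an oracle for a function
$f\in\F_n$ with values in $\{0,\dots,M\}$.

\begin{definition}
The class $\F$ is \emph{oracle-tractable} if there is a randomised algorithm
that, given an instance and $\varepsilon>0$, runs in time polynomial in $n$,
$1/\varepsilon$, and $\log M$, and returns $x$ with
$\E f(x)\le\min f+\varepsilon M$.
\end{definition}

With $\varepsilon=1/(3M)$, such an algorithm returns a minimiser with
probability at least $2/3$.

\begin{definition}
The class $\F$ \emph{requires exponentially many queries} if there are
constants $c,C>0$ such that the following holds for all large $n$. For every
randomised algorithm making at most $2^{cn}$ queries, there is an instance with
$M=Cn$ on which it returns $x$ with $f(x)<\min f+n$ with probability at most
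$2^{-cn}$.
\end{definition}

By Markov's inequality with $\varepsilon=1/(2C)$, no class has both properties.

\subsection{Masks}\label{sec:masks}

For an edge $e=(e_0,e_1)$ of $B$, define the rational polyhedral cone
\[
\C_e=\bigl\{\bigl(\phi(\cdot,e_0),\phi(\cdot,e_1)\bigr)\bigm|\phi\in\F_2\bigr\}
\subseteq\F_1\times\F_1 .
\]
It contains $(u,u)$ for every $u\in\F_1$, and it contains every pair of
constant functions.

\begin{definition}
A \emph{mask} consists of an edge $e$ of $B$, a distribution
$\mu\in\Delta(B)$, and functions $u$ and $v_y$, $y\in B$, such that
$(u,v_y)\in\C_e$ for all $y$ and
\begin{align}
\E_{y\sim\mu}v_y(x)&\ge u(x)\ge0\qquad\text{for all }x\in D,\tag{M1}\label{M1}\\
\E_{y\sim\mu}v_y(y)&<0.\tag{M2}\label{M2}
\end{align}
\end{definition}

\subsection{Main Results}

\begin{theorem}\label{thm:main}
Let $\F$ be the class defined by a finite set $\Omega$ of idempotent fractional
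operations. The following are equivalent:
\begin{enumerate}[(i)]
\item $\F$ is oracle-tractable.
\item $\F$ does not require exponentially many queries.
\item $\F$ has no mask.
\end{enumerate}
Given $\Omega$, one can decide whether these conditions hold.
\end{theorem}

For lattices we obtain a stronger conclusion. It is proved in
Section~\ref{sec:lattice}, which can be read on its own.

\begin{theorem}\label{thm:lattice}
There is a deterministic algorithm that, given finite lattices $L_1,\dots,L_n$,
an integer $M$, and an oracle for a submodular function
$f\colon L_1\times\dots\times L_n\to\{0,\dots,M\}$, finds a minimiser of $f$ in
time polynomial in $\sum_i|L_i|$ and $\log M$.
\end{theorem}

For $k$-submodularity the hard functions can be written down directly.

\begin{theorem}\label{thm:ksub}
Let $k\ge3$ and $n>12$. For every randomised algorithm making at most $m$
queries, there is a $k$-submodular function of $n$ variables, with integer
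values in $[-n,n]$, on which it finds a minimiser with probability at most
$(m+1)\exp(-n/72)$.
\end{theorem}

\begin{proof}
Let $|x|$ be the number of non-zero coordinates of $x$, and let
$t=\lceil5n/12\rceil$. For $y\in\{1,2,3\}^n$, let $A_y(x)$ be the number of
coordinates with $x_i=y_i$, and put
\[
f_y(x)=|x|-2\max\{0,A_y(x)-t\}.
\]
By a theorem of Ward and \v{Z}ivn\'y~\cite{WZ}, a function is $k$-submodular if
and only if two conditions hold. First, it is submodular on each orthant
$\prod_i\{0,b_i\}$. Second, whenever $x_i=0$, the increments caused by changing
$x_i$ to two different non-zero labels have a non-negative sum. On an orthant,
$f_y$ is a modular function plus a concave function of the size of the
intersection with a fixed set, so the first condition holds. The increment is
$1$ for every label other than $y_i$ and $\pm1$ for $y_i$, so the second holds.

Choose $y$ uniformly. For fixed $x$, Hoeffding's inequality gives
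$\Pr[f_y(x)\ne|x|]\le\exp(-n/72)$. Fix the random bits of the algorithm and run
it on the function $|x|$. Except with probability $(m+1)\exp(-n/72)$, the
function $f_y$ agrees with $|x|$ at all the queries and at the output. In that
case the algorithm gives the same output on $f_y$, and its value is
non-negative. But $f_y(y)=2t-n<0$. Averaging over the random bits gives a fixed
$y$ with the stated bound.
\end{proof}

We can now compare the oracle model with Theorem~\ref{thm:old}. A
\emph{sublanguage} of $\F$ is a finite set of rational-valued functions
in $\F$.

\begin{corollary}\label{cor:three}
Exactly one of the following holds, and each case occurs.
\begin{enumerate}[(a)]
\item $\F$ is oracle-tractable, and the BLP solves every sublanguage.
\item $\F$ requires exponentially many queries, and the BLP solves every
sublanguage.
\item $\F$ requires exponentially many queries, and some sublanguage requires
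linear levels of the Lasserre SDP hierarchy.
\end{enumerate}
\end{corollary}

\begin{proof}
Examples are given by lattices, by $3$-submodularity, and by $\Omega=\emptyset$
with $|D|\ge2$. By Theorems~\ref{thm:old} and~\ref{thm:main}, it remains to
find a mask when the BLP fails on a sublanguage $\Gamma$.

Every function in $\F$ with variables indexed by $D$ has a minimiser in $B^D$.
By the minimax theorem, there is therefore a distribution on maps
$p\colon D\to B$ such that $\E f(p(x))\le f(x)$ for all $f\in\F$ and all $x$.
Applying it to an LP solution shows that the BLP also fails on the restriction
of $\Gamma\cup\{u_a\mid a\in B\}$ to $B$. This restriction is a core in the
sense of~\cite{TZ16}. It is proved there that a finite-valued core not solved by
the BLP expresses, using sums, minimisation, and fixing of variables, a binary
function whose minimisers are exactly $(a,b)$ and $(b,a)$ for some $a\ne b$.

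Thus $e=(a,b)$ is an edge with $e\sim(b,a)$, and so $e\sim e$. The witnesses of
these two relations, together with unary functions, show that every function on
$\{a,b\}^2$ extends to a member of $\F_2$. For $y\in\{a,b\}$, choose
$\chi_y\in\F_2$ such that, for $x'\in\{a,b\}$, we have $\chi_y(x',a)=0$, and
$\chi_y(x',b)$ is $-1$ if $x'=y$ and $1$ otherwise.

Let $g$ witness $e\sim e$. Choose $0<t<g(b,a)$ with $g(x,a)\ne g(x,b)+t$ for all
$x\in D$. Choose $w,w'\in\F_1$ with $w(a)=w'(a)=0$, $w(b)=-t$, $w'(b)=t$, and
$w\ge0$ on $B\setminus\{a,b\}$. Put
\[
\phi_y(x,s)=\min_{x'\in\{a,b\}}
\Bigl[K\bigl(g(x,x')+w(x)+w'(x')\bigr)+\chi_y(x',s)\Bigr].
\]
For large $K$ the minimising $x'$ depends only on $x$, and it equals $x$ when
$x\in\{a,b\}$. The function $u=\phi_y(\cdot,a)$ does not depend on $y$. It
vanishes at $a$ and $b$ and is non-negative on $B$, hence on $D$. The functions
$v_y=\phi_y(\cdot,b)$ satisfy $v_a+v_b=2u$ and $v_y(y)=-1$. Taking $\mu$ uniform
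on $\{a,b\}$ and $v_y=u$ for the other labels gives a mask.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We begin with the lower bound.

\begin{lemma}\label{lem:lower}
If $\F$ has a mask, then it requires exponentially many queries.
\end{lemma}

\begin{proof}
Perturb $\mu$ to a rational distribution and add a small constant to all $v_y$
to restore~\eqref{M1}. The conditions on $u$ and the $v_y$ are now linear with
rational coefficients. So we may assume that these functions are
integer-valued and that $\E_{y\sim\mu}v_y(y)\le-3$. For $y\in B^n$, put
\[
f_*(x)=\sum_iu(x_i),\qquad
f_y(x)=\min\Bigl\{f_*(x),\ n+\sum_iv_{y_i}(x_i)\Bigr\}.
\]
For $b\in B$, let $\phi_b\in\F_2$ give the pair $(u,v_b+1)\in\C_e$. Then
$f_y(x)=\min_{s\in\{e_0,e_1\}}\sum_i\phi_{y_i}(x_i,s)$, so $f_y\in\F_n$. After a
common shift, all these functions have values in $\{0,\dots,Cn\}$.

Draw the $y_i$ independently from $\mu$. By~\eqref{M1} and Hoeffding's
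inequality, there is $c'>0$ such that $\Pr[f_y(x)\ne f_*(x)]\le2^{-c'n}$ for
each fixed $x$, and also $\Pr[f_y(y)>-n]\le2^{-c'n}$. Fix the random bits of an
algorithm making $m$ queries and run it on $f_*$. Except with probability
$(m+2)2^{-c'n}$, it gives the same output $x$ on $f_y$, and
$f_y(x)=f_*(x)\ge0\ge\min f_y+n$. Take $c=c'/3$ and average over the random
bits.
\end{proof}

The algorithm rests on the following lemma, which is proved in
Section~\ref{sec:sweep}. From now until the end of that section we divide $f$ by
$M$, so that its values lie in $[0,1]$, and we omit the polynomial dependence of
running times on $\log M$.

\begin{lemma}\label{lem:local}
Suppose that $\F$ has no mask, and let $T$ be a direction. Given $f\in\F_n$,
$a\in B^n$, and $\gamma>0$, one can find in time polynomial in $n$ and
$1/\gamma$ a random point $z\in B^n$ with
\[
\E f(z)\le\min_{y\in E_T(a)}f(y)+\gamma .
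\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have already noted that (i) implies (ii), and Lemma~\ref{lem:lower} shows
that (ii) implies (iii).

Assume (iii). Start from any $a\in B^n$. In each round, replace $a$ by the best
of the following points: $a$ itself, the points of $B^n$ that differ from $a$ in
one coordinate, and the points returned by Lemma~\ref{lem:local} for all
directions, with $\gamma=\varepsilon/(2C_0n)$.

Let $G=f(a)-\min f$. If $G>0$, then Lemma~\ref{lem:decomp}, applied to a
minimiser $y\in B^n$, gives an edge $(a,w)$ with $f(w)\le f(a)-G/(C_0n)$. Either
$w$ differs from $a$ in one coordinate, or $w\in E_T(a)$ for some $T$. Hence the
expected gap after the round is at most $(1-1/(C_0n))G+\gamma$. After
$\lceil C_0n\ln(2/\varepsilon)\rceil$ rounds it is at most $\varepsilon$. This
proves (i).

Finally, a core, its edges, and the cones $\C_e$ can be computed from $\Omega$
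by linear programming and projection. The existence of a mask is then an
existential sentence over the reals, so it is decidable.
\end{proof}

\section{A Sweep Scheme}\label{sec:sweep}

In this section we prove Lemma~\ref{lem:local}. We assume that $\F$ has no mask,
fix a direction $T$ and an edge $e\in T$, and write $\C=\C_e$ and $E=E_T$.

The algorithm moves a known point $z$ one coordinate at a time. The analysis
moves an unknown point $Y$ alongside it, starting from the best point of $E(a)$
and ending at $Y=z$. Each move bounds the decrease of $f(Y)$ from below by a
linear expression in a slice of $f$ at $z$, which the algorithm can query.

\subsection{Inequalities for One Coordinate}

\begin{lemma}\label{lem:pair}
Let $f\in\F_n$, let $i$ be a coordinate, and let $z,y\in D^n$. Suppose that
$y_k=z_k$ or $(z_k,y_k)\in T$ for each $k\ne i$. Then $(f^z_i,f^y_i)\in\C$.
\end{lemma}

\begin{proof}
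Introduce a new variable $s$. For each $k\ne i$ with $y_k=z_k$, fix $x_k$ to
this label. For each other $k\ne i$, add $Kg_k(x_k,s)$ to $f$, where $g_k$
witnesses $(z_k,y_k)\sim e$, and minimise over $x_k$. The result is a function
$\phi(x_i,s)$ in $\F_2$. For large $K$ we have $\phi(\cdot,e_0)=f^z_i$ and
$\phi(\cdot,e_1)=f^y_i$.
\end{proof}

The next lemma lets the unknown label $y$ follow the known label when the latter
moves to~$c$.

\begin{lemma}[Transfer]\label{lem:transfer}
For $c,y\in B$ there are a distribution $P(c,y)\in\Delta(E(c))$ and a signed
measure $d(c,y)$ on $B$, both rational, such that $d(c,y)$ has total mass zero,
$d(c,y)\ge-2C_0\delta_c$ entrywise, and
\begin{equation}\label{eq:transfer}
v(y)\ge P(c,y)(v)+d(c,y)(u)\qquad\text{for all }(u,v)\in\C.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:decomp} to the points $(c,e_0)$ and $(y,e_1)$ of $B^2$.
Test~\eqref{eq:decomp} on functions of the second variable alone. A witness of
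$e$ shows that every $w$ with $\lambda_w>0$ has second coordinate $e_0$ or
$e_1$. The functions $u_{e_0}$ and $u_{e_1}$ then show that
$\sum_b\lambda_{(b,e_1)}=1$. If $\lambda_{(b,e_1)}>0$, then $b=c$ or
$(c,b)\sim e$, so $b\in E(c)$. Put
\[
P(c,y)=\sum_b\lambda_{(b,e_1)}\delta_b,\qquad
d(c,y)=\sum_b\lambda_{(b,e_0)}(\delta_b-\delta_c).
\]
Adding $u(c)$ to both sides of~\eqref{eq:decomp} gives~\eqref{eq:transfer}.
\end{proof}

The following lemma replaces $y$ by a random label whose distribution does not
depend on $y$. It is the only place where we use the absence of masks.

\begin{lemma}[Release]\label{lem:release}
There is a rational polytope $Q$ of tuples $(\kappa,(\beta_y)_{y\in B})$, with
$\kappa\in\Delta(D)$ and $\beta_y\in\RR^D$, with the following properties. Every
point of $Q$ satisfies
\begin{equation}\label{eq:release}
v(y)\ge\kappa(v)+\beta_y(u)\qquad\text{for all }y\in B,\ (u,v)\in\C.
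\end{equation}
For every $\mu\in\Delta(B)$ there are a point of $Q$ and $\rho\in\Delta(B)$ with
\begin{equation}\label{eq:balance}
\E_{y\sim\mu}\beta_y(u)\ge\rho(u)-\kappa(u)\qquad\text{for all }u\in\F_1.
\end{equation}
\end{lemma}

\begin{proof}
First let $\mu$ have full support. Let $\mathcal K$ be the cone of tuples
$(u,(v_y)_{y\in B})$ with $(u,v_y)\in\C$ for all $y$, and write
$\bar v=\E_{y\sim\mu}v_y$. Every tuple in $\mathcal K$ satisfies
\[
\E_{y\sim\mu}v_y(y)\ge\min_{D}(\bar v-u)+\min_Bu .
\]
Indeed, otherwise we would obtain a mask by subtracting $\min u$ from $u$ and
subtracting the whole right-hand side from each $v_y$. By the minimax theorem,
applied to the part of $\mathcal K$ in a cube centred at the origin, there are
$\kappa\in\Delta(D)$ and $\rho\in\Delta(B)$ such that the linear functional
\[
\sum_y\mu(y)\bigl(v_y(y)-\kappa(v_y)\bigr)-(\rho-\kappa)(u)
\]
is non-negative on $\mathcal K$.

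The dual of an intersection of polyhedral cones is the sum of their duals. So
this functional is a sum over $y$ of functionals of $(u,v_y)$, each non-negative
on $\C$. The $y$th of them must have the form
$\mu(y)(v_y(y)-\kappa(v_y)-\beta_y(u))$, and
$\sum_y\mu(y)\beta_y=\rho-\kappa$. This gives~\eqref{eq:release}
and~\eqref{eq:balance}.

The tuples satisfying~\eqref{eq:release} with $\kappa\in\Delta(D)$ form a
rational polyhedron that does not depend on $\mu$. Write it as the sum of a
polytope $Q$ and its recession cone. Elements of the recession cone have
$\kappa=0$ and $\beta_y(u)\le0$ for all $u\in\F_1$. Discarding the recession
part therefore preserves~\eqref{eq:balance}. The case of general $\mu$ follows
from the compactness of $Q\times\Delta(B)$.
\end{proof}

Since $\F_1$ is finitely generated, the point of $Q$ and $\rho$ can be found from
$\mu$ by a linear program of constant dimension.

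To control error terms we need to know how slices can differ from each other.
Say that $h\colon B\to\RR$ is of the \emph{first kind} if $h=(u-v)|_B$ with
$(u,v)\in\C$. Say that it is of the \emph{second kind} if $h=(u-v)|_B$ with
$u,v\in\F_1$ and $h(b)=h(b')$ for all $(b,b')\in T$. Fix a basis $H$ of the span
of these functions, with each member of $H$ of one of the two kinds.

\begin{lemma}\label{lem:span}
For $f\in\F_n$ and $z,z'\in B^n$, the function $h=(f^z_i-f^{z'}_i)|_B$ lies in
the span of $H$.
\end{lemma}

\begin{proof}
The edges connect $B$. Indeed, if $b\ne y$, then Lemma~\ref{lem:decomp} gives an
edge from $b$ along which $u_y$ decreases. So we may assume that $z$ and $z'$
differ in one coordinate $k\ne i$ and that $e'=(z_k,z'_k)$ is an edge. If $e'$ or
its reverse is in $T$, then $h$ or $-h$ is of the first kind by
Lemma~\ref{lem:pair}.

Otherwise we claim that $h$ is of the second kind. Suppose that $h(b)\ne h(b')$
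for some $(b,b')\in T$. Fixing all variables of $f$ other than $x_i$ and $x_k$
gives a function in $\F_2$ with a non-zero mixed difference on
$\{b,b'\}\times\{z_k,z'_k\}$. By adding unary functions, we can make it zero at
two opposite corners and positive at the other two. Adding large multiples of
witnesses of the two edges makes it positive on the rest of $B^2$. Thus $(b,b')$
is related by $\sim$ to $e'$ or to its reverse, a contradiction.
\end{proof}

\subsection{Plans}

Let $R\ge2$ be an integer, and put $W=R^2$ and $N=RW$. A \emph{plan} for a
coordinate consists of labels $c_1,\dots,c_N\in B$, a point
$(\kappa,(\beta_y))\in Q$, and an offset $\tau\in\{0,\dots,W-1\}$. The offset
divides the $N$ steps into $R$ \emph{phases}
$J_r=\{s_{r-1}+1,\dots,s_r\}$, where
\[
s_0=0,\qquad s_r=rW-\tau\quad(0<r<R),\qquad s_R=N.
\]
The \emph{position} after phase $r$ is $c_{s_r}$ for $0<r<R$, and a label drawn
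from $\kappa$ for $r=R$.

Given a plan and $y\in B$, consider the Markov chain with $y_0=y$ and
$y_j\sim P(c_j,y_{j-1})$. Define signed measures
\[
t_r(y)=\sum_{j\in J_r}\E d(c_j,y_{j-1})\quad(r<R),\qquad
t_R(y)=\sum_{j\in J_R}\E d(c_j,y_{j-1})+\E\beta_{y_N}.
\]
They can be computed exactly, and $\sum_r\|t_r(y)\|=O(N)$. We want a random plan
for which $t_r$ is, on average, $r/R$ times the old position minus the new one.

\begin{lemma}\label{lem:plan}
Given $a\in B$, $\mu\in\Delta(E(a))$, and $R$, one can sample a plan with the
following property in time polynomial in $R$ and the encoding length of $\mu$.
Let $\alpha_0=\delta_a$, and let $\alpha_r$ be the distribution of the position
after phase $r$. There are signed measures $\zeta_1,\dots,\zeta_R$ on $B$ such
that
\begin{equation}\label{eq:plan}
\E_{\mathrm{plan},\,y\sim\mu}t_r(y)(u)\ge
\frac rR(\alpha_{r-1}-\alpha_r)(u)+\zeta_r(u)\qquad\text{for all }u\in\F_1,
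\end{equation}
and
\begin{equation}\label{eq:errors}
\|\zeta_R\|=O(1/R),\qquad\Bigl\|\sum_r\zeta_r\Bigr\|=O(1/R),\qquad
\sum_r|\zeta_r(h)|=O(1/\sqrt R)\quad(h\in H).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Construction.} Put $\theta_j=j/N$. A \emph{profile} is a sequence
$\pi_1,\dots,\pi_N\in\Delta(B)$. Given a profile, draw $c_j\sim\pi_j$ and
$y_0\sim\mu$ independently and run the chain. Let $\mu_j$ be the distribution of
$y_j$ and let $d_j=\E d(c_j,y_{j-1})$; these can be computed exactly. Apply
Lemma~\ref{lem:release} to $\mu_N$ to obtain a point of $Q$ and a distribution
$\rho$, and set $\pi_{N+1}=\rho$. The next profile is given by the simultaneous
update
\begin{equation}\label{eq:update}
\pi_j\ \leftarrow\ \pi_j+\frac{d_j+\theta_j(\pi_{j+1}-\pi_j)}{2C_0+1}
\qquad(1\le j\le N).
\end{equation}
This is a distribution, because $d_j$ has mass zero and $d_j\ge-2C_0\pi_j$. We
then round it to a distribution with denominator $N^2$.

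Starting from an arbitrary profile, generate $N^2$ profiles in this way and
choose one of them uniformly. The plan consists of labels drawn from this
profile, the associated point of $Q$, and an independent uniform offset.

Let a bar denote the average over the $N^2$ profiles. Put $\bar\pi_0=\delta_a$
and $x_j=\bar\pi_j-\bar\pi_{j+1}$ for $0\le j\le N$. Summing~\eqref{eq:update}
over the iterations gives
\begin{equation}\label{eq:stationary}
\bar d_j=\theta_jx_j+\xi_j,\qquad\|\xi_j\|=O(N^{-2})\qquad(1\le j\le N).
\end{equation}
Any sum of consecutive $x_j$ has norm at most $2$. Hence, by summation by parts,
for every monotone sequence of reals $w_j$ indexed by an interval,
\begin{equation}\label{eq:abel}
\Bigl\|\sum_jw_jx_j\Bigr\|=O\bigl(\max_j|w_j|\bigr).
\end{equation}

\medskip\noindent
\emph{Bounded variation.} We show that, for each $h\in H$,
\begin{equation}\label{eq:bv}
\sum_{j=1}^N\min(\theta_j,1-\theta_j)\,|x_j(h)|=O(1).
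\end{equation}
For a fixed pair $(u,v)\in\C$, let
\[
\sigma_j(u,v)=\bar\mu_{j-1}(v)-\bar\mu_j(v)-\bar d_j(u).
\]
This is non-negative by~\eqref{eq:transfer}. Its sum over $j$ is $O(1)$, since
$\|\sum_j\bar d_j\|=O(1)$ by~\eqref{eq:stationary} and~\eqref{eq:abel}.

If $h=(u-v)|_B$ is of the first kind, then
$\bar d_j(h)=\sigma_j(v,v)-\sigma_j(u,v)$. By~\eqref{eq:stationary},
$\sum_j\theta_j|x_j(h)|=O(1)$.

If $h=(u-v)|_B$ is of the second kind, then $\bar\mu_j(h)=\bar\pi_j(h)$ for
$0\le j\le N$, because $y_0\in E(a)$ and $y_j\in E(c_j)$. Therefore
\[
\sigma_j(u,u)-\sigma_j(v,v)=x_{j-1}(h)-\theta_jx_j(h)-\xi_j(h),
\]
and so
\[
\sum_{j=1}^N(1-\theta_j)|x_j(h)|
\le|x_N(h)|+\sum_{j=1}^N\bigl|x_{j-1}(h)-\theta_jx_j(h)\bigr|=O(1).
\]
This proves~\eqref{eq:bv}.

\medskip\noindent
\emph{The error terms.} Define
\[
\zeta_r=\E_\tau\sum_{j\in J_r}\bar d_j-\frac rR(\alpha_{r-1}-\alpha_r)\quad(r<R),
\qquad
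\zeta_R=\E_\tau\sum_{j\in J_R}\bar d_j-(\alpha_{R-1}-\bar\pi_{N+1}).
\]
Then~\eqref{eq:plan} is an equality for $r<R$. For $r=R$ it follows
from~\eqref{eq:balance}, as $\bar\rho=\bar\pi_{N+1}$ and $\bar\kappa=\alpha_R$.

For $r<R$ we have $\alpha_r=\E_\tau\bar\pi_{s_r}$. Hence
\[
\alpha_{r-1}-\alpha_r=\E_\tau\Bigl[\sum_{j\in J_r}x_j+x_{s_{r-1}}-x_{s_r}\Bigr]
\quad(r<R),\qquad
\alpha_{R-1}-\bar\pi_{N+1}=\E_\tau\Bigl[\sum_{j\in J_R}x_j+x_{s_{R-1}}\Bigr].
\]
For $0<r<R$, the index $s_r$ is uniform on $W$ consecutive integers, so
$\|\E_\tau x_{s_r}\|\le2/W$. The term $x_{s_0}$ enters $\zeta_1$ with the factor
$1/R$. Together with~\eqref{eq:stationary}, this gives
\[
\sum_r\|\zeta_r-m_r\|=O(1/R),\qquad\text{where}\quad
m_r=\E_\tau\sum_{j\in J_r}\Bigl(\theta_j-\frac rR\Bigr)x_j .
\]
It thus suffices to prove~\eqref{eq:errors} for the $m_r$.

For $j\in J_r$ we have $(r-2)/R\le\theta_j\le r/R$. So~\eqref{eq:abel} gives
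$\|m_r\|=O(1/R)$ for every $r$, which includes the first bound.

Step $j$ lies in phase $r(j)=\min\{R,\lceil(j+\tau)/W\rceil\}$, and
$\E_\tau r(j)=\min\{R,(j+W-1)/W\}$. Therefore $\sum_rm_r=\sum_jw_jx_j$ with
$w_j=\max\{j-N,1-W\}/N$. These weights are monotone and at most $1/R$ in absolute
value, so~\eqref{eq:abel} gives the second bound.

For the third bound, the $O(\sqrt R)$ phases with $r\le\sqrt R+2$ or
$r\ge R-\sqrt R$ contribute $O(1/R)$ each. Every step of any other phase has
$\min(\theta_j,1-\theta_j)\ge1/\sqrt R$. By~\eqref{eq:bv}, these phases
contribute at most $(2/R)\cdot O(\sqrt R)$ in total.
\end{proof}

\subsection{Sweeps}

Let $f\in\F_n$ have values in $[0,1]$, let $a\in B^n$, and let
$\mu=(\mu_1,\dots,\mu_n)$ with $\mu_i\in\Delta(E(a_i))$. A \emph{sweep} is the
following procedure.
\begin{enumerate}
\item For each $i$, independently sample a plan for $(a_i,\mu_i)$ by
Lemma~\ref{lem:plan}. Set $z=a$.
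\item For $r=1,\dots,R$, and within each $r$ for $i=1,\dots,n$: query the slice
$u_{r,i}=f^z_i$, and then set $z_i$ to the position of coordinate $i$ after
phase $r$.
\end{enumerate}
Let $z^r$ be the value of $z$ after phase $r$, with $z^0=a$. A second subscript
$i$ will refer to the plan of coordinate $i$. Define
\[
\psi_i(b)=\sum_rt_{r,i}(b)(u_{r,i}),\qquad
\psi(y)=f(z^R)+\sum_i\psi_i(y_i),\qquad
\psi(\mu)=f(z^R)+\sum_i\mu_i(\psi_i).
\]

\begin{lemma}\label{lem:sweep}
A sweep has the following properties.
\begin{enumerate}[(a)]
\item $\E\psi(y)\le f(y)$ for every $y\in E(a)$.
\item $\E\psi(\mu)\ge\frac1R\sum_{r=0}^{R-1}\E f(z^r)-O(n/\sqrt R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Condition on the plans. Run a process $Y$ alongside the sweep, starting at
$y$. When coordinate $i$ is handled in phase $r$, let $Y_i$ take the steps in
$J_r$ of its Markov chain. If $r=R$, then afterwards set $Y_i$ equal to the new
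value of $z_i$, which is a fresh sample from $\kappa_i$. At the end $Y=z^R$.

While coordinate $i$ is handled, every $k\ne i$ has $Y_k=z_k$ or
$(z_k,Y_k)\in T$. By Lemma~\ref{lem:pair}, $(u_{r,i},f^Y_i)\in\C$. So,
conditionally on the past, the expected decrease of $f(Y)$ in step $j$ is at
least $d(c_j,Y_i)(u_{r,i})$ by~\eqref{eq:transfer}. In the final replacement it
is at least $\beta_{Y_i}(u_{R,i})$ by~\eqref{eq:release}. The Markov chain of
coordinate $i$ is independent of the slices $u_{r,i}$. Summing over all steps
gives $f(y)-\E f(z^R)\ge\sum_i\E\psi_i(y_i)$.

(b) The slice $u_{r,i}$ is determined by the positions of the other coordinates,
so it is independent of the plan and the positions of coordinate $i$. Its mean
$\bar u_{r,i}$ lies in $\F_1$. Put $F_r=\E f(z^r)$. By independence,
$(\alpha_{r-1,i}-\alpha_{r,i})(\bar u_{r,i})$ is the expected decrease of $f(z)$
when $z_i$ is updated in phase $r$. The sum of these terms over $i$ is
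$F_{r-1}-F_r$. Hence~\eqref{eq:plan} gives
\[
\E\psi(\mu)\ge F_R+\sum_{r=1}^R\frac rR(F_{r-1}-F_r)
+\sum_{i,r}\zeta_{r,i}(\bar u_{r,i})
=\frac1R\sum_{r=0}^{R-1}F_r+\sum_{i,r}\zeta_{r,i}(\bar u_{r,i}).
\]
For each $i$, write
\[
\sum_r\zeta_{r,i}(\bar u_{r,i})=\Bigl(\sum_r\zeta_{r,i}\Bigr)(f^a_i)
+\zeta_{R,i}(\bar u_{R,i}-f^a_i)+\sum_{r<R}\zeta_{r,i}(\bar u_{r,i}-f^a_i).
\]
The first two terms are $O(1/R)$ by~\eqref{eq:errors}. Before phase $R$, the
point $z$ lies in $B^n$. So for $r<R$, Lemma~\ref{lem:span} shows that
$(\bar u_{r,i}-f^a_i)|_B$ lies in the span of $H$. Its values lie in $[-1,1]$, so
its coefficients in the fixed basis $H$ are $O(1)$. By~\eqref{eq:errors}, the
last term is $O(1/\sqrt R)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Perform $S$ sweeps from $a$, with inputs $\mu^1,\dots,\mu^S$ and outputs
$\psi^1,\dots,\psi^S$. Each coordinate $i$ chooses $\mu^s_i$ by online gradient
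descent on the earlier loss vectors $\psi^1_i,\dots,\psi^{s-1}_i$. For any $S$
linear losses of size $O(N)$ on a simplex of constant dimension, this method has
regret $O(N\sqrt S)$~\cite{Zink}. Rounding the iterates to a polynomially fine
grid does not affect this bound. Thus, for every $y\in E(a)$,
\[
\frac1S\sum_s\psi^s(\mu^s)\le\frac1S\sum_s\psi^s(y)+O(nN/\sqrt S).
\]
Return the best of the points $z^0,\dots,z^{R-1}$ over all sweeps; call it $z$.
Applying Lemma~\ref{lem:sweep} to each sweep, conditionally on the earlier ones,
gives
\[
\E f(z)\le f(y)+O(n/\sqrt R)+O(nN/\sqrt S).
\]
Take $R$ to be a large constant multiple of $(n/\gamma)^2$, and then $S$ a large
constant multiple of $(nN/\gamma)^2$.
\end{proof}

\section{An Exact Sweep for Lattices}\label{sec:lattice}

In this section we prove Theorem~\ref{thm:lattice}. On a lattice, a coordinate
can choose its move after seeing the current slice. This removes the randomness
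and allows exponentially small error.

\subsection{Rates}

Let $L$ be a finite lattice with top element $1$, let $\mu\in\Delta(L)$ be
rational, and let $K$ be a positive integer. A \emph{move} from $a$ to $c>a$ is a
chain $a=c_0<c_1<\dots<c_m=c$. For a function $u$ on the interval $[a,1]$ and
$q\ge0$, its \emph{$q$-gain} is
\begin{equation}\label{eq:gain}
\sum_{j=1}^m\Bigl(\E_{y\sim\mu}u\bigl((y\vee c_{j-1})\wedge c_j\bigr)-u(c_{j-1})\Bigr)
-q\bigl(u(c)-u(a)\bigr).
\end{equation}
The gain is linear in $u$ and additive under concatenation of moves. Repeating an
element of the chain does not change it.

For $a\ne1$, a \emph{$q$-barrier at $a$} is a non-decreasing submodular function
$v$ on $[a,1]$ for which every move from $a$ has negative $q$-gain. For
non-decreasing $v$, the sum in~\eqref{eq:gain} lies between $0$ and $v(c)-v(a)$.
This has the following consequences.
\begin{itemize}
\item There is no $0$-barrier, and every barrier has $v(c)>v(a)$ for all $c>a$.
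\item A $q$-barrier is a $q'$-barrier for all $q'>q$.
\item The indicator function of $\{c\mid c>a\}$ is a $q$-barrier for all $q>1$.
\end{itemize}
Define the \emph{rate} $q(a)$ to be the least multiple $q$ of $1/K$ for which
there is a $q$-barrier at $a$. Then $1/K\le q(a)\le1+1/K$. Put $q(1)=0$.

For given $q$, the existence of a barrier is a linear program of size polynomial
in $|L|$. Its variables are $v$ and potentials $p$, with $p(a)=0$, $p(c)\le-1$
for $c>a$, and $p(c)-p(b)$ at least the $q$-gain of the one-step move from $b$ to
$c$ whenever $a\le b<c$. By binary search, all rates can be computed in time
polynomial in $|L|$, $\log K$, and the encoding length of $\mu$.

\begin{lemma}\label{lem:move}
Let $u\colon L\to[0,M]$ be submodular and let $a\ne1$. There is a move from $a$
to some $c$ with $q(c)\le q(a)$ whose $q(a)$-gain for $u$ is at least $-M/K$.
\end{lemma}

\begin{proof}
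Let $w$ be any submodular function on $[a,1]$. If $x\le z$, and $x'$ and $z'$
minimise $w$ on $[x,1]$ and $[z,1]$ respectively, then
\[
w(x'\vee z')\le w(z')+w(x')-w(x'\wedge z')\le w(z').
\]
Hence $w$ has a largest minimiser $x^*$ on $[x,1]$, and $x\mapsto x^*$ is
order-preserving. Call $x$ \emph{closed} if $x^*=x$; every $x^*$ is closed. The
function $\hat w(x)=w(x^*)$ is non-decreasing and at most $w$. It is submodular,
since
\[
w(x^*)+w(z^*)\ge w(x^*\wedge z^*)+w(x^*\vee z^*)\ge\hat w(x\wedge z)+\hat w(x\vee z)
\]
for all $x,z\in[a,1]$.

\medskip\noindent
\textbf{Claim.} Let $q\ge0$ be a multiple of $1/K$, and let $b$ be closed with
$q(b)>q$. There is a move from $b$ to some $c$ with $q(c)\le q$ whose $q$-gain
for $w$ is non-negative.

\medskip
Since $\hat w$ is not a $q$-barrier at $b$, some move $b=c_0<\dots<c_m$ has
non-negative $q$-gain for $\hat w$. Consider the chain
$b=c_0^*\le\dots\le c_m^*$. We have $w(c_j^*)=\hat w(c_j)$, and for all $y$,
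\[
w\bigl((y\vee c_{j-1}^*)\wedge c_j^*\bigr)\ge
\hat w\bigl((y\vee c_{j-1}^*)\wedge c_j^*\bigr)\ge
\hat w\bigl((y\vee c_{j-1})\wedge c_j\bigr).
\]
So this chain has non-negative $q$-gain for $w$, and it ends at a closed element
strictly above $b$. Repeat until the rate is at most $q$. This terminates because
$q(1)=0$, and the claim follows.

If $a$ is closed for $u$, apply the claim with $w=u$ and $q=q(a)-1/K$. Raising
$q$ to $q(a)$ lowers the gain by at most $M/K$.

Otherwise, let $v$ be a $q(a)$-barrier at $a$. Take the least $t\ge0$ such that
$a$ minimises $w=u+tv$ on $[a,1]$. Then $w$ has another minimiser there: by
minimality of $t$ if $t>0$, and because $a$ is not closed for $u$ if $t=0$. So
$a^*>a$ for $w$, and $w(a^*)=w(a)=\min w$. The one-step move from $a$ to $a^*$
therefore has non-negative $q(a)$-gain for $w$. If $q(a^*)>q(a)$, extend it using
the claim with $q=q(a)$. The resulting move has non-negative gain for $u+tv$ and
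negative gain for $v$. Hence it has non-negative gain for $u$.
\end{proof}

Such a move can be found by a longest-path computation in the order of $L$.

\subsection{Proof of Theorem~\ref{thm:lattice}}

Let $\ell=\sum_i|L_i|$, $K=2(\ell+1)M$, and $\Pi=\prod_i\Delta(L_i)$. We identify
points of $\prod_iL_i$ with the vertices of $\Pi$.

\begin{lemma}\label{lem:cut}
Given a rational $\mu\in\Pi$, one can compute in polynomial time a point
$z\in\prod_iL_i$ and an affine function $\psi$ on $\Pi$ such that
$|\psi|\le(\ell+1)M$, $\psi(y)\le f(y)$ for all $y\in\prod_iL_i$, and
$f(z)\le\psi(\mu)+1/2$.
\end{lemma}

\begin{proof}
Compute the rates $q_i$ on $L_i$ with respect to $\mu_i$. Start with $z$ equal to
the bottom element $z^0$ and with $\psi$ equal to the constant $f(z^0)$. Until
$z$ is the top element, choose $i$ maximising $q_i(z_i)$, query $u=f^z_i$, and
move $z_i$ as in Lemma~\ref{lem:move}. For each step $b<c$ of the move, add
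$u((y_i\vee b)\wedge c)-u(b)$ to $\psi(y)$. Then $\psi$ is a sum of unary
functions, so it extends affinely to $\Pi$. There are at most $\ell$ steps, which
gives the bound on $|\psi|$.

Suppose that a step takes $z$ to $z'$ by changing $z_i$ from $b$ to $c$.
Submodularity, applied to $y\vee z$ and $z'$, gives
\[
f(y\vee z)-f(z)\ge f(y\vee z')-f(z')+u\bigl((y_i\vee b)\wedge c\bigr)-u(b).
\]
The quantity $f(y\vee z)-f(z)$ equals $f(y)-f(z^0)$ at the start and $0$ at the
end. Summing over all steps gives $f(y)\ge\psi(y)$.

Let $z^1,\dots,z^m$ be the points reached after the successive moves, and let
$q^1,\dots,q^m$ be the rates used. By Lemma~\ref{lem:move} and the choice of $i$,
we have $1+1/K\ge q^1\ge\dots\ge q^m>0$. With $q^0=1$ and $q^{m+1}=0$,
\[
\psi(\mu)\ge f(z^0)+\sum_{j=1}^mq^j\bigl(f(z^j)-f(z^{j-1})\bigr)-\frac{\ell M}K
=\sum_{j=0}^m(q^j-q^{j+1})f(z^j)-\frac{\ell M}K .
\]
The coefficients $q^j-q^{j+1}$ sum to $1$. The first is at least $-1/K$ and the
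others are non-negative. Hence $\psi(\mu)\ge\min_jf(z^j)-(\ell+1)M/K$, and we
return the best $z^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We may assume that $\ell>n$ and regard $\Pi$ as a full-dimensional polytope in
$\RR^{\ell-n}$. Let $y^*$ be a minimiser of $f$. Put $\eta=1/(8(\ell+1)M)$ and
$\Pi'=(1-\eta)y^*+\eta\Pi$. Every function $\psi$ produced by
Lemma~\ref{lem:cut} is at most $\min f+1/4$ on $\Pi'$. If the point $z$ produced
with it is not a minimiser, then $\psi(\mu)\ge\min f+1/2$ by integrality. In that
case $\psi$ separates $\mu$ from $\Pi'$.

Run the central-cut ellipsoid method~\cite{GLS}, starting from a ball containing
$\Pi$. At a centre outside $\Pi$, cut with a violated inequality of $\Pi$. At a
centre $\mu\in\Pi$, apply Lemma~\ref{lem:cut}, record $z$, and cut with $\psi$;
stop if $\psi$ is constant. Until a minimiser is recorded, every ellipsoid
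contains $\Pi'$. The volume of $\Pi'$ is at least $(\eta/\ell)^{\ell}$, so this
can last only for a number of iterations polynomial in $\ell$ and $\log M$. After
that many iterations, the best recorded point is a minimiser.
\end{proof}

\end{document}
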